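\documentclass{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,bm}
\usepackage{algorithm,algpseudocode}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\va}{\bm{a}}
\newcommand{\vb}{\bm{b}}
\newcommand{\vg}{\bm{g}}
\newcommand{\vv}{\bm{v}}
\newcommand{\vw}{\bm{w}}
\newcommand{\vx}{\bm{x}}
\newcommand{\vy}{\bm{y}}
\newcommand{\vz}{\bm{z}}
\newcommand{\vDelta}{\bm{\Delta}}
\newcommand{\mA}{\mathbf{A}}
\newcommand{\mB}{\mathbf{B}}
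\newcommand{\mC}{\mathbf{C}}
\newcommand{\mM}{\mathbf{M}}
\newcommand{\mR}{\mathbf{R}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Gap}{\mathrm{Gap}}
\newcommand{\Proj}{\mathrm{Proj}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Relay}{\textsc{Relay}}
\newcommand{\SparseCCE}{\textsc{SparseCCE}}
\newcommand{\defeq}{\coloneqq}

\title{Efficiently Computing Coarse Correlated Equilibria\\ of Constant Sparsity in Two-Player Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A coarse correlated equilibrium (CCE) is \emph{$T$-sparse} if it is a mixture of $T$ product distributions, which is what $T$ rounds of no-regret learning produce. For small constant $\epsilon$, the known polynomial-time algorithms for $\epsilon$-CCE all need a sparsity that grows with the size of the game. In three-player extensive-form games such growth is unavoidable, under complexity assumptions on $\mathsf{PPAD}$. Whether it is also unavoidable with two players has remained open.

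We show that it is not. For every $T$ and $\delta>0$, we compute a uniform $T$-sparse $\frac{1/4+\delta}{T}$-CCE of any two-player game, in normal form or in extensive form with perfect recall. The algorithm is deterministic and runs in time polynomial in the size of the game, $T$ and $1/\delta$. Hence sparsity $\lceil 1/(3\epsilon)\rceil$ suffices for an $\epsilon$-CCE, however large the game is. The previous bound was $O(\log m/\epsilon)$ for $m\times m$ games, and polynomial in the size of the tree for extensive-form games.

We treat the $T$ components as a team facing an adversary who picks a deviation. As in the computation of equilibria in adversarial team Markov games, we read the adversary's strategy off the Lagrange multipliers of a proximal program. We then feed that strategy back into the components, a little at a time. The nonconvexity of the problem reduces to one error term per step, and these terms cancel when consecutive components are filled along a circular arc.
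\end{abstract}

\tableofcontents

\section{Introduction}

No-regret learning is the standard route to equilibrium in large games, and its output has a special form. After $T$ rounds, the average distribution of play is a uniform mixture of $T$ product distributions. It is a \emph{coarse correlated equilibrium (CCE)}~\citep{MV78} up to the players' average regret. \citet{FGK23} called such a mixture \emph{$T$-sparse}. Sparsity interpolates between two well-understood problems. A $1$-sparse CCE is a Nash equilibrium, which is intractable already with two players~\citep{DGP09,CDT09,Rub16}, while an unrestricted CCE of a normal-form game solves a linear program. Moreover, a lower bound on the sparsity attainable in polynomial time is a lower bound on the number of rounds of every efficient learning procedure, even a centralized one.

The known upper bounds all depend on the dimension. In a two-player game with $m$ actions per player, multiplicative weights gives an $\epsilon$-CCE of sparsity $O(\log m/\epsilon^2)$. Optimistic and clairvoyant variants improve the dependence on $\epsilon$, down to $O(\log m/\epsilon)$~\citep{DFG21,PSS22}. In extensive-form games the factor $\log m$ becomes a polynomial in the size of the tree~\citep{FKLL22}. To our knowledge, a bound independent of the dimension was available only when $\epsilon$ is so large that an $\epsilon$-Nash equilibrium can be found outright, which currently means $\epsilon>0.30954$~\citep{LL26}.

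Recent hardness results suggest that this dependence is inherent. \citet{AKSZ24} proved that in extensive-form games with $M$ nodes, polynomial-time algorithms need sparsity $2^{\log^{1/2-o(1)}M}$ to reach a small constant $\epsilon$. \citet{PR24} raised the bound to $2^{\log^{1-o(1)}M}$. Both results assume that $\mathsf{PPAD}$ is sufficiently hard, and both reductions need a third player. For two players, hardness is known when the CCE must also nearly maximize welfare~\citep{AKS24}. This leaves the following question, in normal form as well as in extensive form:
\begin{equation}
\label{qst}
\parbox{0.85\textwidth}{\centering\emph{In two-player games, must the sparsity of an efficiently computable $\epsilon$-CCE grow with the size of the game?}}
\tag{$\bigstar$}
\end{equation}
We answer it in the negative, for every $\epsilon>0$.

\subsection{Our Results}

We consider two-player general-sum games with payoffs in $[0,1]$, given in normal form or in extensive form with perfect recall. Both are instances of the bilinear games defined in Section~\ref{sec:games}. We write $|\calG|$ for the encoding length of the game.

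\begin{theorem}[Informal]
\label{thm:informal}
There is a deterministic algorithm (\SparseCCE) that, for any integer $T\geq 1$ and any $\delta>0$, computes a uniform $T$-sparse $\frac{1/4+\delta}{T}$-CCE of a two-player game $\calG$ in time
\[
\poly\left(|\calG|,\,T,\,\frac1\delta\right).
\]
In particular, an $\epsilon$-CCE of sparsity $\lceil 1/(3\epsilon)\rceil$ can be computed in time $\poly(|\calG|,1/\epsilon)$.
\end{theorem}

The theorem has several consequences. First, the lower bounds of \citet{AKSZ24} and \citet{PR24} cannot be extended to two players. At constant accuracy, two-player extensive-form games need constant sparsity, whereas three-player ones need superpolylogarithmic sparsity under their assumptions. Second, in the language of learning, the theorem produces $T$ rounds of play in which each player's \emph{total} regret is at most $1/4+\delta$. Our algorithm is centralized and is not a learning dynamic. What it shows is that computing sparse CCEs is no obstacle to such regret. Third, the guarantee is informative for very small $T$: one shared random bit suffices for a $(1/8+\delta)$-CCE. As a by-product, the case $T=1$ gives a $(1/4+\delta)$-Nash equilibrium.

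The method also covers many players, as long as they interact in pairs, as they do in polymatrix games.

\begin{theorem}[Informal]
\label{thm:informal-pairwise}
In an $n$-player game with pairwise interactions, an $\epsilon$-CCE of sparsity $O(\min\{n,\epsilon^{-2}\log n\}/\epsilon)$ can be computed in time $\poly(|\calG|,1/\epsilon)$. The sparsity does not depend on the number of actions.
\end{theorem}

\subsection{Overview of Techniques}

Our approach is related to the work of \citet{KAPVCS23} on adversarial team Markov games. There, a team minimizes a nonsmooth function, the value of the adversary's best response. An arbitrary best response is of no use as an equilibrium strategy for the adversary. Their key idea is to add a quadratic proximal term to the team's program and to read the right strategy off its Lagrange multipliers. Our smoothing step can be written in a similar form, though we use none of their theorems.

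A sparse CCE is also a team problem. Fix a weight $\rho$ on the first player and $1-\rho$ on the second. The weighted regret of profiles $\vz_1,\dots,\vz_T$ can be written as
\[
\max_{\vw}\ \sum_{k=1}^T(\vw-\vz_k)^\top\mA\vz_k
\]
for a suitable matrix $\mA$. The $T$ components form a team that minimizes this nonconvex function, and an adversary picks the deviation $\vw$. Stationarity for the team is not what we need, since we must make the value itself small. We use instead a special feature of this team game: the adversary's strategies are strategy profiles, so the team can play them. We build the components out of the adversary's multipliers, in small increments.

Suppose that a fraction $t_k$ of component $k$ has been filled. Imagine that every component is completed with the deviation $\vw$ itself. The adversary's payoff is then linear in $\vw$, except for the single term
\[
\sigma\cdot\vw^\top\mA\vw,\qquad\text{where }\sigma\defeq\sum_{k=1}^Tt_k(1-t_k).
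\]
We drop this term, which vanishes at the start and at the end. What remains is a max-function, and its proximal program is convex. Our main observation is that adding the multiplier $\vw$ to the components changes the resulting potential by $-(\text{change in }\sigma)\cdot\vw^\top\mA\vw$, up to second-order terms (Lemma~\ref{lem:identity}). So the team pays only while $\sigma$ decreases.

Filling the components one after another would cost up to $1/4$ for each of them. Instead, we fill the second half of component $k$ together with the first half of component $k+1$, moving $(t_k,t_{k+1})$ along a circle on which $\sigma$ is constant. The team then pays only for the second half of the last component.

\begin{proposition}[Informal]
For every weight $\rho$, we can compute $T$ profiles whose weighted total regret is at most $1/4+\delta$.
\end{proposition}

It remains to control both players at once. Because of the proximal term, the output is a Lipschitz function of $\rho$. At $\rho=1$ the first player has small regret, at $\rho=0$ the second does, and in between at least one of them does. Bisection finds a weight at which both do.

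\section{Preliminaries}

Section~\ref{sec:games} introduces the games we study, and Section~\ref{sec:cce} defines sparse equilibria. Section~\ref{sec:pairwise} describes the extension to more players.

\paragraph{Notation.} We let $[T]\defeq\{1,\dots,T\}$. Superscripts index the steps of an algorithm, and the subscript $k$ indexes components. The norm $\|\cdot\|$ is the Euclidean norm for vectors and the spectral norm for matrices. $\Proj_{\calZ}$ is the Euclidean projection onto $\calZ$.

\subsection{Two-Player Bilinear Games}
\label{sec:games}

A \emph{bilinear game} $\calG=(\calX,\calY,\mR,\mC)$ consists of the following.
\begin{itemize}
\item The strategy sets $\calX\subseteq[0,1]^{d_1}$ and $\calY\subseteq[0,1]^{d_2}$ are nonempty polytopes, given by linear inequalities with integer coefficients.
\item The matrices $\mR$ and $\mC$ have rational entries in $[-1,1]$. The payoffs at $(\vx,\vy)\in\calX\times\calY$ are $\vx^\top\mR\vy$ and $\vx^\top\mC\vy$, and both lie in $[0,1]$.
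\end{itemize}
We set $\calZ\defeq\calX\times\calY$ and $d\defeq d_1+d_2$. Normal-form games are the case in which $\calX$ and $\calY$ are simplices. Extensive-form games with perfect recall, including those with chance moves and private information, are bilinear games through the sequence form (Appendix~\ref{app:seq}).

\subsection{Regret and Sparse Equilibria}
\label{sec:cce}

The \emph{regrets} of a sequence of profiles $\vz_k=(\vx_k,\vy_k)\in\calZ$, $k\in[T]$, are
\[
\Reg_1\defeq\max_{\vx\in\calX}\sum_{k=1}^T(\vx-\vx_k)^\top\mR\vy_k,
\qquad
\Reg_2\defeq\max_{\vy\in\calY}\sum_{k=1}^T\vx_k^\top\mC(\vy-\vy_k).
\]

\begin{definition}[Sparse CCE]
\label{def:cce}
Draw $k\in[T]$ from a distribution $\mu$, and let the players independently follow their strategies in $\vz_k$. This is a \emph{$T$-sparse $\epsilon$-CCE} if no player can gain more than $\epsilon$ in expectation by switching to a strategy that does not depend on $k$. It is \emph{uniform} if $\mu$ is.
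\end{definition}

Thus $\vz_1,\dots,\vz_T$ form a uniform $T$-sparse $\epsilon$-CCE exactly when $\max\{\Reg_1,\Reg_2\}\leq\epsilon T$.

\paragraph{Weighted regret.} For $\rho\in[0,1]$, let
\[
\mA_\rho\defeq\begin{pmatrix}\mathbf 0&\rho\,\mR\\(1-\rho)\,\mC^\top&\mathbf 0\end{pmatrix}.
\]
For $\vw=(\vx',\vy')$ and $\vz=(\vx,\vy)$ we have $\vw^\top\mA_\rho\vz=\rho\,\vx'^\top\mR\vy+(1-\rho)\,\vx^\top\mC\vy'$. For any $d\times d$ matrix $\mA$, define
\[
\Gap_{\mA}(\vz_1,\dots,\vz_T)\defeq\max_{\vw\in\calZ}\sum_{k=1}^T(\vw-\vz_k)^\top\mA\vz_k .
\]
The maximum separates over the two players, so
\begin{equation}
\label{eq:weighted}
\Gap_{\mA_\rho}=\rho\,\Reg_1+(1-\rho)\,\Reg_2 .
\end{equation}
Most of our analysis needs only the following properties, which $(\calZ,\mA_\rho)$ has for every $\rho$.

\begin{definition}
A pair $(\calZ,\mA)$ is \emph{admissible} if $\calZ\subseteq[0,1]^d$ is a nonempty polytope, the entries of $\mA$ lie in $[-1,1]$, and $Q(\vz)\defeq\vz^\top\mA\vz$ lies in $[0,1]$ for all $\vz\in\calZ$.
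\end{definition}

For an admissible pair, $\|\mA\|\leq d$ and $\|\vz\|\leq\sqrt d$ for all $\vz\in\calZ$.

\subsection{Games with Pairwise Interactions}
\label{sec:pairwise}

An \emph{$n$-player pairwise game}, $n\geq2$, has strategy polytopes $\calX_i\subseteq[0,1]^{d_i}$ and payoffs
\[
u_i(\vx_1,\dots,\vx_n)=\sum_{j\neq i}\vx_i^\top\mA_{ij}\vx_j\in[0,1],
\]
where the matrices $\mA_{ij}$ have rational entries in $[-1,1]$. Regrets and sparse CCEs are defined as above. Let $\calZ\defeq\prod_i\calX_i$. For a distribution $\bm\rho$ over the players, let $\mA_{\bm\rho}$ have off-diagonal blocks $\rho_i\mA_{ij}$ and zero diagonal blocks. Then $(\calZ,\mA_{\bm\rho})$ is admissible and $\Gap_{\mA_{\bm\rho}}=\sum_i\rho_i\Reg_i$.

\section{Main Result}

Section~\ref{sec:algo} describes the algorithm. Section~\ref{sec:analysis} bounds the weighted regret, and Section~\ref{sec:extension} turns that bound into one for each player. Complete proofs are in the Appendix. Throughout, we assume without loss of generality that $1/\delta$ is a positive integer.

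\subsection{Our Algorithm}
\label{sec:algo}

The core of the algorithm is a subroutine, \Relay\ (Algorithm~\ref{alg:relay}). For each $k\in[T]$ it maintains a number $t_k\in[0,1]$ and a vector $\va_k\in t_k\calZ$, the part of component $k$ that has been filled so far.

\paragraph{The schedule.} The numbers $t_k$ do not depend on the payoffs. For $\tau\in[0,1]$, let
\[
\alpha(\tau)\defeq\frac{\tau^2}{1+\tau^2},\qquad\beta(\tau)\defeq\frac12+\frac{\tau}{1+\tau^2}.
\]
Here $\alpha$ rises from $0$ to $1/2$, and $\beta$ rises from $1/2$ to $1$. There are $T+1$ phases of $N$ steps each, so $S\defeq(T+1)N$ steps in total. For $s=pN+j$ with $0\leq p\leq T$ and $0\leq j\leq N$, and for $k\in[T]$, set
\begin{equation}
\label{eq:schedule}
t_k^{(s)}\defeq
\begin{cases}
1,&k<p;\\
\beta(j/N),&k=p;\\
\alpha(j/N),&k=p+1;\\
0,&k>p+1.
\end{cases}
\end{equation}
The two ways of writing a multiple of $N$ give the same values. Every $t_k^{(s)}$ equals $0$ at $s=0$ and $1$ at $s=S$.

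\begin{algorithm}[ht]
\caption{$\Relay(\calZ,\mA,T,\delta)$}
\label{alg:relay}
\begin{algorithmic}[1]
\State $\eta\gets\delta/d$; \quad $N\gets36(T+1)d^4/\delta^2$; \quad $S\gets(T+1)N$
\State $\va_k^{(0)}\gets\bm0$ for all $k\in[T]$
\For{$s\gets0,1,\dots,S-1$}
\State $\vg^{(s)}\gets\sum_{k=1}^T\big(t_k^{(s)}\mA-(1-t_k^{(s)})\mA^\top\big)\va_k^{(s)}$ \label{line:g}
\State $\vw^{(s)}\gets\Proj_{\calZ}\big(\vg^{(s)}/\eta\big)$ \Comment{the multiplier of \eqref{eq:prox}}
\State $\va_k^{(s+1)}\gets\va_k^{(s)}+\big(t_k^{(s+1)}-t_k^{(s)}\big)\vw^{(s)}$ for all $k\in[T]$
\EndFor
\State \Return $\vz_k\defeq\va_k^{(S)}$ for $k\in[T]$
\end{algorithmic}
\end{algorithm}

The main algorithm, \SparseCCE\ (Algorithm~\ref{alg:main}), runs \Relay\ inside a bisection on the weight $\rho$. In its first line, $\eta$ and $S$ are the parameters of \Relay\ at precision $\delta/2$.

\begin{algorithm}[ht]
\caption{$\SparseCCE(\calG,T,\delta)$}
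\label{alg:main}
\begin{algorithmic}[1]
\State $\Lambda\gets3Td^2(1+Td^2/\eta)^S$; \quad $\rho_-\gets0$; \quad $\rho_+\gets1$
\While{$\Lambda(\rho_+-\rho_-)>\delta/2$}
\State $\rho\gets(\rho_-+\rho_+)/2$
\State Compute $\Reg_1$ for the output of $\Relay(\calZ,\mA_\rho,T,\delta/2)$
\State \textbf{if} $\Reg_1\leq1/4+\delta/2$ \textbf{then} $\rho_+\gets\rho$ \textbf{else} $\rho_-\gets\rho$
\EndWhile
\State \Return $\Relay(\calZ,\mA_{\rho_+},T,\delta/2)$
\end{algorithmic}
\end{algorithm}

\subsection{Analyzing \Relay}
\label{sec:analysis}

We first explain Line~\ref{line:g}. If component $k$ were completed with $\vw$, it would become $\hat\vz_k\defeq\va_k+(1-t_k)\vw$. Expanding the adversary's payoff gives
\[
\sum_{k=1}^T(\vw-\hat\vz_k)^\top\mA\hat\vz_k=\langle\vw,\vg\rangle-\sum_{k=1}^TQ(\va_k)+\sigma\,Q(\vw),
\qquad\sigma\defeq\sum_{k=1}^Tt_k(1-t_k),
\]
with $\vg$ as in Line~\ref{line:g}. Without the last term, the adversary's best-response value is governed by $\phi(\vg)\defeq\max_{\vw\in\calZ}\langle\vw,\vg\rangle$.

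The adversary's strategy comes from the proximal program of $\phi$, whose variables are $(\vg',v)\in\R^d\times\R$:
\begin{equation}
\label{eq:prox}
\min\ v+\frac1{2\eta}\|\vg'-\vg\|^2
\qquad\text{s.t.}\qquad
\langle\vz,\vg'\rangle\leq v\ \text{ for every vertex $\vz$ of $\calZ$}.
\tag{Prox}
\end{equation}
Its optimal value is the Moreau envelope $\phi_\eta(\vg)$. The program may have exponentially many constraints, but we never write it down.

\begin{lemma}[The multipliers are a strategy profile]
\label{lem:prox}
Any optimal Lagrange multipliers of \eqref{eq:prox} form a distribution over the vertices of $\calZ$, whose mean is $\vw=\Proj_{\calZ}(\vg/\eta)$. Moreover,
\begin{enumerate}
\item[(i)] $\phi(\vg)-\eta d/2\leq\phi_\eta(\vg)\leq\phi(\vg)$; and
\item[(ii)] $\phi_\eta(\vg+\vDelta)\leq\phi_\eta(\vg)+\langle\vw,\vDelta\rangle+\|\vDelta\|^2/(2\eta)$ for all $\vDelta\in\R^d$.
\end{enumerate}
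\end{lemma}

We measure progress by the potential
\[
\Phi^{(s)}\defeq\phi_\eta\big(\vg^{(s)}\big)-\sum_{k=1}^TQ\big(\va_k^{(s)}\big),
\]
where $\vg^{(S)}$ is also defined by the formula of Line~\ref{line:g}. The following exact identity is the heart of the proof. It holds because the profile added to the components is the same one that appears in part~(ii) above.

\begin{lemma}[One-step identity]
\label{lem:identity}
Let $\sigma^{(s)}\defeq\sum_kt_k^{(s)}(1-t_k^{(s)})$. For $0\leq s<S$,
\[
\big\langle\vw^{(s)},\vg^{(s+1)}-\vg^{(s)}\big\rangle-\sum_{k=1}^T\Big(Q\big(\va_k^{(s+1)}\big)-Q\big(\va_k^{(s)}\big)\Big)
=\big(\sigma^{(s)}-\sigma^{(s+1)}\big)\,Q\big(\vw^{(s)}\big).
\]
\end{lemma}

We know nothing about $Q(\vw^{(s)})$ except that it lies in $[0,1]$. However, it is the same number for all components, and the schedule exploits this.

\begin{lemma}[The schedule]
\label{lem:schedule}
The increments $h_k^{(s)}\defeq t_k^{(s+1)}-t_k^{(s)}$ are nonnegative and satisfy $\sum_kh_k^{(s)}\leq2/N$. The sequence $\sigma^{(s)}$ rises monotonically from $0$ to $1/4$ in phase $0$, equals $1/4$ throughout phases $1,\dots,T-1$, and falls monotonically to $0$ in phase $T$.
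\end{lemma}

Together, the three lemmas give the guarantee of \Relay\ (Appendix~\ref{app:relay}).

\begin{proposition}
\label{prop:relay}
For every admissible pair $(\calZ,\mA)$, the output of $\Relay(\calZ,\mA,T,\delta)$ satisfies $\vz_1,\dots,\vz_T\in\calZ$ and
\[
\Gap_{\mA}(\vz_1,\dots,\vz_T)\leq\frac14+\delta .
\]
\end{proposition}

The dimension affects the number of steps $S$, but not the number of components.

\subsection{Efficient Extension to Individual Regrets}
\label{sec:extension}

Regrets can be negative, so a bound on \eqref{eq:weighted} alone says little about either player. We therefore search over the weight. Fix $T$ and the precision, and let $\Reg_i(\rho)$ be the regret of player $i$ for the output of \Relay\ on $\mA_\rho$.

\begin{lemma}[Continuity in the weight]
\label{lem:lipschitz}
For all $\rho,\rho'\in[0,1]$,
\[
|\Reg_2(\rho)-\Reg_2(\rho')|\leq\Lambda|\rho-\rho'|,\qquad\text{where }\Lambda\defeq3Td^2(1+Td^2/\eta)^S.
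\]
\end{lemma}

The constant $\Lambda$ is exponentially large, but bisection pays only for its logarithm. All computations can be done exactly.

\begin{lemma}[Running time]
\label{lem:bits}
For rational input, \Relay\ can be executed in exact arithmetic in time polynomial in $T$, $1/\delta$ and the encoding length of $(\calZ,\mA)$.
\end{lemma}

We arrive at the precise form of Theorem~\ref{thm:informal}, proved in Appendix~\ref{app:individual}.

\begin{theorem}
\label{thm:main}
For every bilinear game $\calG$, $\SparseCCE(\calG,T,\delta)$ runs in time $\poly(|\calG|,T,1/\delta)$ and returns $\vz_1,\dots,\vz_T\in\calZ$ with
\[
\max\{\Reg_1,\Reg_2\}\leq\frac14+\delta .
\]
\end{theorem}

Taking $\delta=1/12$ and $T=\lceil1/(3\epsilon)\rceil$ gives an $\epsilon$-CCE, which settles Question~\eqref{qst}.

With more players the weights are no longer one-dimensional. We then concatenate several runs of \Relay, with weights chosen by multiplicative updates (Appendix~\ref{app:pairwise}).

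\begin{theorem}
\label{thm:pairwise}
Let $\calG$ be an $n$-player pairwise game, let $\epsilon\in(0,1]$, and set $T\defeq\lceil1/\epsilon\rceil$ and $K\defeq32T^2\lceil\log_2n\rceil$. An $\epsilon$-CCE of $\calG$ of sparsity at most $T\min\{n,K\}$ can be computed deterministically in time $\poly(|\calG|,1/\epsilon)$.
\end{theorem}

\section{Further Related Work}

\paragraph{Sparse Equilibria.} \citet{FGK23} introduced sparse CCEs to prove lower bounds for learning in Markov games. One of their results concerns two players, with components restricted to Markov policies. It does not conflict with ours, because payoffs are not bilinear in Markov policies. \citet{AKSZ24} and \citet{PR24} carried the approach to extensive-form games. \citet{AKS24,AKS25} proved lower bounds in normal-form games, for welfare-maximizing sparse CCEs and for sparse correlated equilibria. Theorem~\ref{thm:main} concerns neither of those problems. Sparsity should also be distinguished from support size~\citep{BBP14}: our components are mixed strategies and may have full support.

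\paragraph{Fast No-Regret Learning.} Optimistic and clairvoyant dynamics~\citep{DFG21,PSS22,FKLL22} have regret that grows slowly with $T$, or not at all, but that scales with the range of a regularizer. For dynamics that learn the game from the payoffs of each round, a dependence on the dimension is necessary. \citet{Tsu26} proves an $\Omega(\log m/T)$ lower bound on the convergence rate of deterministic dynamics, already in zero-sum games. Our algorithm avoids such bounds because it reads the whole game and takes many internal steps per component.

\paragraph{Approximate Nash Equilibria.} For $T=1$, a line of work has reduced the error attainable in polynomial time to $0.3393+\delta$~\citep{TS08}, $1/3+\delta$~\citep{DFM23} and $0.30954+\delta$~\citep{LL26}; see \citet{SJF26} for symmetric games. \citet{TS08} already used dual solutions of a regret-minimization program as strategies. \citet{BBM10} start from the zero-sum game $\mR-\mC$, which is what Line~\ref{line:g} encodes when $T=1$ and $t_1=\rho=1/2$. Bisection over a scalar parameter was used by \citet{AGMSS21} for games of rank one.

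\paragraph{Adversarial Teams and Smoothing.} Recovering an adversary's strategy by duality goes back to \citet{vSK97}, and a proximal version appears in \citet{KAPVCS23}. Lemma~\ref{lem:prox} is standard convex analysis, and $\phi_\eta$ is the smoothing of \citet{Nes05}. Building a mixed strategy from small increments resembles fictitious play~\citep{Bro51} and the continuous greedy algorithm~\citep{CCPV11}.

\section{Conclusions}

We have shown that in two-player games an $\epsilon$-CCE of sparsity $O(1/\epsilon)$ can be computed in polynomial time, whatever the size of the game. Three questions remain. First, we prove no lower bound, and we do not know whether the rate $1/T$ is optimal. In particular, we do not determine the complexity of computing an \emph{exact} $2$-sparse CCE. Changing the schedule alone will not improve our analysis, since $\sigma\geq1/4$ whenever some component is half full. Second, our identity relies on pairwise interactions. The known lower bounds for three players are for extensive-form games, so constant sparsity in three-player normal-form games remains open. Third, it would be interesting to know whether a similar guarantee holds for correlated equilibria.

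\appendix

\section{Additional Preliminaries}

\subsection{The Sequence Form}
\label{app:seq}

Consider a two-player extensive-form game with perfect recall, rational data, and payoffs in $[0,1]$ at the leaves. We use the following facts~\citep{vS96}. A strategy of the first player is represented by its \emph{realization plan} $\vx$, which lists, for each of the player's own action sequences, the probability of playing all of its actions. The realization plans form a polytope $\calX\subseteq[0,1]^{d_1}$, whose description has size polynomial in the tree. Every point of $\calX$ can be converted in polynomial time into a behavioral strategy that induces it. The same holds for the second player.

The first player's expected payoff is $\vx^\top\mR\vy$. Here $\mR_{ij}$ sums, over the leaves reached by the sequences $i$ and $j$, the payoff times the probability of the chance moves leading there. These entries are nonnegative. Choosing pure strategies with $x_i=y_j=1$ shows that $\mR_{ij}\leq\vx^\top\mR\vy\leq1$. The same applies to $\mC$. Hence the game is a bilinear game, and the deviations in Definition~\ref{def:cce} are all the strategies of the extensive-form game.

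\subsection{Projections and the Proximal Program}

\begin{fact}
\label{fact:proj}
The Euclidean projection onto a nonempty closed convex set is $1$-Lipschitz. The projection of a rational point onto a nonempty polytope given by rational inequalities can be computed exactly in polynomial time, since it solves a convex quadratic program~\citep{KTK80}.
\end{fact}

\begin{proof}[Proof of Lemma~\ref{lem:prox}]
The program \eqref{eq:prox} is convex and strictly feasible, and it has an optimal solution $(\tilde\vg,\phi(\tilde\vg))$. Hence optimal multipliers $\lambda(\vz)\geq0$ exist and strong duality holds. The Lagrangian is
\[
v+\frac1{2\eta}\|\vg'-\vg\|^2+\sum_{\vz}\lambda(\vz)\big(\langle\vz,\vg'\rangle-v\big).
\]
It is bounded below in $v$ only if $\sum_{\vz}\lambda(\vz)=1$. In that case, put $\vw\defeq\sum_{\vz}\lambda(\vz)\vz\in\calZ$. The minimum over $\vg'$ is attained only at $\vg'=\vg-\eta\vw$, and it equals $\langle\vw,\vg\rangle-\frac\eta2\|\vw\|^2$. Therefore
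\begin{equation}
\label{eq:dual}
\phi_\eta(\vg)=\max_{\vw\in\calZ}\Big\{\langle\vw,\vg\rangle-\frac\eta2\|\vw\|^2\Big\}.
\end{equation}
Completing the square shows that the unique maximizer is $\vw=\Proj_{\calZ}(\vg/\eta)$. This is the mean of any optimal multipliers, and $\tilde\vg=\vg-\eta\vw$.

Part (i) follows from \eqref{eq:dual} and $0\leq\|\vw\|^2\leq d$. For part (ii), the point $(\tilde\vg,\phi(\tilde\vg))$ is also feasible for the program at $\vg+\vDelta$. Thus
\[
\phi_\eta(\vg+\vDelta)\leq\phi(\tilde\vg)+\frac1{2\eta}\|\vg-\tilde\vg+\vDelta\|^2
=\phi_\eta(\vg)+\langle\vw,\vDelta\rangle+\frac1{2\eta}\|\vDelta\|^2.\qedhere
\]
\end{proof}

\section{Proof of the Bound on the Weighted Regret}
\label{app:relay}

We prove the identity, then the properties of the schedule, and then combine them.

\begin{proof}[Proof of Lemma~\ref{lem:identity}]
Fix $s$ and drop the superscripts. Write $h_k\defeq t_k^{(s+1)}-t_k^{(s)}$ and $t_k'\defeq t_k+h_k$. The $k$-th term of $\vg$ changes by
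\begin{align}
\vDelta_k&\defeq\big(t_k'\mA-(1-t_k')\mA^\top\big)(\va_k+h_k\vw)-\big(t_k\mA-(1-t_k)\mA^\top\big)\va_k\notag\\
&\;=h_k(\mA+\mA^\top)\va_k+h_k\big(t_k'\mA-(1-t_k')\mA^\top\big)\vw.\label{eq:Delta}
\end{align}
Since $\vw^\top\mA^\top\vw=Q(\vw)$, we get
\[
\langle\vw,\vDelta_k\rangle=h_k\vw^\top(\mA+\mA^\top)\va_k+h_k(2t_k'-1)\,Q(\vw).
\]
On the other hand,
\[
Q(\va_k+h_k\vw)-Q(\va_k)=h_k\vw^\top(\mA+\mA^\top)\va_k+h_k^2\,Q(\vw).
\]
The terms involving $\va_k$ cancel, and the difference of the two expressions is
\[
h_k(2t_k+h_k-1)\,Q(\vw)=\big(t_k(1-t_k)-t_k'(1-t_k')\big)\,Q(\vw).
\]
Summing over $k$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:schedule}]
For $\tau\in[0,1]$, the derivatives
\[
\alpha'(\tau)=\frac{2\tau}{(1+\tau^2)^2}\qquad\text{and}\qquad\beta'(\tau)=\frac{1-\tau^2}{(1+\tau^2)^2}
\]
lie in $[0,1]$. At most two components move in a step, so the increments are nonnegative and sum to at most $2/N$. Next,
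\[
\alpha(\tau)\big(1-\alpha(\tau)\big)=\frac{\tau^2}{(1+\tau^2)^2}
\qquad\text{and}\qquad
\beta(\tau)\big(1-\beta(\tau)\big)=\frac14-\frac{\tau^2}{(1+\tau^2)^2}.
\]
The first expression increases from $0$ to $1/4$ on $[0,1]$, because $\tau/(1+\tau^2)$ increases from $0$ to $1/2$. Components with $t_k\in\{0,1\}$ contribute nothing to $\sigma$. By \eqref{eq:schedule}, with $\tau=j/N$, the value $\sigma$ therefore equals the first expression in phase $0$, the sum of the two in phases $1,\dots,T-1$, and the second expression in phase $T$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:relay}]
We have $\va_k^{(s)}=\sum_{r<s}h_k^{(r)}\vw^{(r)}$, where the weights are nonnegative and sum to $t_k^{(s)}$. By convexity $\va_k^{(s)}\in t_k^{(s)}\calZ$. In particular, $\|\va_k^{(s)}\|\leq\sqrt d$ and $\vz_k\in\calZ$.

\paragraph{One step.} In \eqref{eq:Delta}, the first term has norm at most $2h_kd^{3/2}$ and the second at most $h_kd^{3/2}$. By Lemma~\ref{lem:schedule},
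\[
\big\|\vg^{(s+1)}-\vg^{(s)}\big\|\leq\frac{6d^{3/2}}N .
\]
Lemma~\ref{lem:prox}(ii) and Lemma~\ref{lem:identity} now give
\begin{equation}
\label{eq:step}
\Phi^{(s+1)}-\Phi^{(s)}\leq\big(\sigma^{(s)}-\sigma^{(s+1)}\big)\,Q\big(\vw^{(s)}\big)+\frac{18d^3}{\eta N^2}.
\end{equation}

\paragraph{Summing over the steps.} Recall that $0\leq Q(\vw^{(s)})\leq1$. By Lemma~\ref{lem:schedule}, the first term on the right of \eqref{eq:step} is nonpositive in phase $0$ and zero in phases $1,\dots,T-1$. Over phase $T$ it sums to at most $1/4$. The second terms sum to
\[
S\cdot\frac{18d^3}{\eta N^2}=\frac{18(T+1)d^4}{\delta N}=\frac\delta2 .
\]
Also $\Phi^{(0)}=\phi_\eta(\bm0)\leq0$. Hence $\Phi^{(S)}\leq1/4+\delta/2$.

\paragraph{The final potential.} At step $S$ every $t_k$ equals $1$, so $\vg^{(S)}=\sum_k\mA\vz_k$. By Lemma~\ref{lem:prox}(i),
\[
\Gap_{\mA}(\vz_1,\dots,\vz_T)=\phi\big(\vg^{(S)}\big)-\sum_{k=1}^TQ(\vz_k)\leq\Phi^{(S)}+\frac{\eta d}2\leq\frac14+\delta.\qedhere
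\]
\end{proof}

\section{Proof of the Extension to Individual Regrets}
\label{app:individual}

\begin{proof}[Proof of Lemma~\ref{lem:lipschitz}]
Mark the quantities of the run on $\mA_{\rho'}$ with a bar, and let $\xi\defeq|\rho-\rho'|$. Both runs use the same schedule. Define $e^{(0)}\defeq\xi$ and
\[
e^{(s)}\defeq\xi+\max_{r<s}\big\|\vw^{(r)}-\bar\vw^{(r)}\big\|\qquad\text{for }s\geq1.
\]
Then $\|\va_k^{(s)}-\bar\va_k^{(s)}\|\leq e^{(s)}-\xi$ for every $k$.

Let $\mM_k\defeq t_k^{(s)}\mA_\rho-(1-t_k^{(s)})\mA_\rho^\top$. The entries of $\mA_\rho-\mA_{\rho'}$ have absolute value at most $\xi$, so $\|\mM_k\|\leq d$ and $\|\mM_k-\bar\mM_k\|\leq d\xi$. Therefore
\[
\big\|\vg^{(s)}-\bar\vg^{(s)}\big\|\leq T\Big(d\,\big(e^{(s)}-\xi\big)+d^{3/2}\xi\Big)\leq Td^2e^{(s)}.
\]
By Fact~\ref{fact:proj}, $\|\vw^{(s)}-\bar\vw^{(s)}\|\leq(Td^2/\eta)\,e^{(s)}$. Hence $e^{(s+1)}\leq(1+Td^2/\eta)\,e^{(s)}$, and
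\[
\|\vz_k-\bar\vz_k\|\leq e^{(S)}\leq(1+Td^2/\eta)^S\xi\qquad\text{for all }k\in[T].
\]
For any $\vy\in\calY$, the numbers $\vx_k^\top\mC\vy$ and $\bar\vx_k^\top\mC\vy$ differ by at most $d^{3/2}e^{(S)}$. The numbers $\vx_k^\top\mC\vy_k$ and $\bar\vx_k^\top\mC\bar\vy_k$ differ by at most twice that. Summing over $k$ and maximizing over $\vy$ gives
\[
|\Reg_2(\rho)-\Reg_2(\rho')|\leq3Td^{3/2}e^{(S)}\leq\Lambda\xi.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bits}]
There are polynomially many steps, and each consists of matrix--vector products and one projection. All computed numbers have polynomially bounded absolute value. By Fact~\ref{fact:proj}, it suffices to bound the bit length of their denominators.

Write $\calZ=\{\vz:\mB\vz\leq\vb\}$ with $\mB$ and $\vb$ integral. The projection $\vw$ of a point $\vv$ lies in the relative interior of a face of $\calZ$, so it is also the projection of $\vv$ onto the affine hull of that face. Hence, for some set $I$ of linearly independent rows of $\mB$,
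\[
\vw=\vv-\mB_I^\top\big(\mB_I\mB_I^\top\big)^{-1}(\mB_I\vv-\vb_I),
\]
with $\vw=\vv$ if $I$ is empty. So if $D$ is a common denominator of $\vv$, then $D\det(\mB_I\mB_I^\top)$ is one of $\vw$. The bit length of this determinant is polynomial in that of $\mB$.

The numbers $t_k^{(s)}$ have the common denominator $D_t\defeq2\prod_{j=0}^N(N^2+j^2)$, which has $O(N\log N)$ bits. Let $D_A$ be the least common denominator of the entries of $\mA$. Suppose that $E^{(s)}$ is a common denominator of $\vw^{(0)},\dots,\vw^{(s-1)}$, with $E^{(0)}\defeq1$. The vector $\vg^{(s)}$ is linear in these vectors and $1/\eta$ is an integer, so $D_t^2D_AE^{(s)}$ is a common denominator of $\vg^{(s)}/\eta$. We may thus take
\[
E^{(s+1)}\defeq D_t^2D_A\det\big(\mB_I\mB_I^\top\big)\,E^{(s)}.
\]
The bit length grows by an additive polynomial term in each step, so it stays polynomial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
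Let $\theta\defeq1/4+\delta/2$. By Proposition~\ref{prop:relay} and \eqref{eq:weighted},
\begin{equation}
\label{eq:all-rho}
\rho\,\Reg_1(\rho)+(1-\rho)\,\Reg_2(\rho)\leq\theta\qquad\text{for all }\rho\in[0,1].
\end{equation}
We claim that the loop maintains the invariant
\[
\Reg_1(\rho_+)\leq\theta\qquad\text{and}\qquad\Reg_2(\rho_-)\leq\theta .
\]
It holds initially, by \eqref{eq:all-rho} at $\rho=1$ and $\rho=0$. If the midpoint $\rho\in(0,1)$ has $\Reg_1(\rho)\leq\theta$, then setting $\rho_+\gets\rho$ preserves it. Otherwise \eqref{eq:all-rho} forces $\Reg_2(\rho)\leq\theta$, and setting $\rho_-\gets\rho$ preserves it.

At termination we have $\Reg_1(\rho_+)\leq\theta$, and Lemma~\ref{lem:lipschitz} gives
\[
\Reg_2(\rho_+)\leq\Reg_2(\rho_-)+\Lambda(\rho_+-\rho_-)\leq\theta+\frac\delta2=\frac14+\delta .
\]

The loop runs $\lceil\log_2(2\Lambda/\delta)\rceil=O(S\log(Td/\delta))$ times, and this also bounds the bit length of every $\rho$ up to a constant factor. Each iteration calls \Relay\ afresh, which takes polynomial time by Lemma~\ref{lem:bits}, and solves one linear program to evaluate $\Reg_1$.
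\end{proof}

\section{Proof for Games with Pairwise Interactions}
\label{app:pairwise}

The weights are chosen by the standard multiplicative update~\citep{AHK12}. We include the calculation.

\begin{proof}[Proof of Theorem~\ref{thm:pairwise}]
Let $\kappa\defeq1/(8T)$ and $p_i^{(1)}\defeq1$ for all $i\in[n]$. For $j=1,\dots,K$, do the following.
\begin{enumerate}
\item Let $\bm\rho^{(j)}$ be the distribution proportional to $\bm p^{(j)}$, and run $\Relay(\calZ,\mA_{\bm\rho^{(j)}},T,1/4)$. Call its output the $j$-th \emph{block}.
\item For each player $i$, compute $\Reg_i/T\in[-1,1]$ for this block. Round it up to an integer multiple of $\kappa$, and call the result $r_i^{(j)}\in[-1,1]$.
\item Set $p_i^{(j+1)}\defeq p_i^{(j)}\big(1+\kappa r_i^{(j)}\big)$.
\end{enumerate}
Because of the rounding, the weights have polynomial bit length. By Lemma~\ref{lem:bits}, the procedure runs in polynomial time.

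Proposition~\ref{prop:relay} gives $\sum_i\rho_i^{(j)}r_i^{(j)}\leq1/(2T)+\kappa=5\kappa$, and hence
\[
\sum_ip_i^{(K+1)}\leq n\exp(5\kappa^2K).
\]
Since $\ln(1+u)\geq u-u^2$ for $|u|\leq1/2$, we also have $\ln p_i^{(K+1)}\geq\kappa\sum_jr_i^{(j)}-\kappa^2K$. Combining the two bounds, every player $i$ satisfies
\[
\frac1K\sum_{j=1}^Kr_i^{(j)}\leq6\kappa+\frac{\ln n}{\kappa K}\leq8\kappa=\frac1T\leq\epsilon .
\]

Thus the polytope of distributions $\mu$ on $[K]$ with $\sum_j\mu_jr_i^{(j)}\leq1/T$ for all $i$ is nonempty. To sparsify, consider the linear program of minimizing $\theta$ subject to $\sum_j\mu_jr_i^{(j)}\leq\theta$ for all $i\in[n]$, over $\theta\in\R$ and distributions $\mu$. Its value is at most $1/T$. Compute an optimal vertex. At a vertex, $K+1$ linearly independent constraints are tight, and only $n+1$ constraints are not of the form $\mu_j\geq0$. So $\mu$ has at most $\min\{n,K\}$ nonzero entries.

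Finally, draw a block $j$ from $\mu$ and then a uniformly random profile from that block. Conditioned on $j$, any fixed deviation of player $i$ gains at most $r_i^{(j)}$. Overall it gains at most $\sum_j\mu_jr_i^{(j)}\leq\epsilon$. This is an $\epsilon$-CCE of sparsity at most $T\min\{n,K\}$.
\end{proof}

\end{document}
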